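\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{proposition}[subsection]{Proposition}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{corollary}[subsection]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[subsection]{Definition}
\newtheorem{notation}[subsection]{Notation}
\newtheorem{remark}[subsection]{Remark}
\numberwithin{equation}{subsection}
\newcommand{\ZZ}{\mathbb Z}\newcommand{\QQ}{\mathbb Q}\newcommand{\FF}{\mathbb F}
\newcommand{\DD}{\mathbb D}\newcommand{\BB}{\mathbb B}
\newcommand{\cK}{\mathcal K}\newcommand{\cR}{\mathcal R}\newcommand{\cZ}{\mathcal Z}
\newcommand{\rH}{\mathrm H}\newcommand{\tP}{\widetilde{\mathrm P}}
\newcommand{\eps}{\varepsilon}\newcommand{\cl}{\mathrm{cl}}

\begin{document}
\title{The Gouv\^ea--Mazur conjecture and the iterated logarithm}
\author{Claude}
\date{Autonomous unpublished manuscript}

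\begin{abstract}
Let $p\ge5$. In every tame level, and with no condition on residual Galois representations, we prove that the $U_p$-slopes at most $h$ depend only on the weight modulo $(p-1)p^{M(h)}$, where $M(h)=O(h\,3^{\log^*h})$ and $\log^*$ is the iterated logarithm. The proof is local at $p$. We also show that in this local setting the expected linear bound is false: for a suitable module with irreducible residual representation, $M(h)$ must exceed a constant times $h\log^*h$ infinitely often.
\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Local constancy of slopes}
Fix a prime $p\ge5$ and an integer $N\geq1$ prime to $p$. The \emph{slopes} in weight $k$ are the $p$-adic valuations of the eigenvalues of $U_p$ on $S_k(\Gamma_0(Np))$. Call a function $M$ a \emph{modulus of constancy} if the slopes $\le h$, counted with multiplicity, are the same in weights $k$ and $k'$ whenever
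\[
k,k'>2h+2\qquad\text{and}\qquad k\equiv k'\pmod{(p-1)p^{M(h)}}.
\]
Gouv\^ea and Mazur \cite{GM} conjectured that $M(h)=h$ has this property. Coleman \cite{Co2} proved that some modulus exists, and Wan \cite{Wan} found a quadratic one. After the counterexample of Buzzard and Calegari \cite{BC}, the conjecture took its present form: there is a \emph{linear} modulus, depending on $p$ and $N$ \cite[Conjecture 1.18]{LTXZ}.

Liu, Truong, Xiao and Zhao \cite{LTXZ} proved the ghost conjecture of Bergdall and Pollack \cite{BP} when $p\ge11$ and the residual representation is reducible and very generic at $p$. With work of Ren \cite{Ren}, this gives a linear modulus for the corresponding part of $S_k(\Gamma_0(Np))$. L.~Wang \cite{LW} has extended their theorem to further reducible cases. The argument of \cite{LTXZ} is local: it attaches spaces of forms and an operator $U_p$ to any \emph{projective augmented module}, an abstract version of completed homology. For residual representations that are irreducible at $p$, the ghost series no longer predicts the slopes, and we know of no bound in the literature better than Wan's.

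\subsection{Statement of main theorems}
Let $\log^*h$ be the number of times one must apply $\log_2$ to $h$ to reach a number $\le1$. The function $3^{\log^*h}$ grows more slowly than every fixed iterate of the logarithm.

\begin{theorem}\label{T:global}
Let $p\ge5$ and $p\nmid N$. The spaces $S_k(\Gamma_0(Np))$ admit a modulus of constancy
\[
M(h)=O_{p,N}\big(h\,3^{\log^*h}\big)\qquad(h\ge1).
\]
\end{theorem}

Our second theorem shows that an iterated logarithm really occurs in the local problem. Augmented modules and their slopes are recalled in Section~\ref{S:forms}. Moduli of constancy are defined for them as above, on each component of weight space.

\begin{theorem}\label{T:local}
Let $p\ge5$.
\begin{enumerate}
\item Every projective augmented module has a modulus of constancy $O(h\,3^{\log^*h})$.
\item There are a projective augmented module and a constant $c>0$ such that every modulus of constancy satisfies $M(h)\ge c\,h\log^*h$ for infinitely many integers $h$. In particular, the local form of the Gouv\^ea--Mazur conjecture is false.
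\end{enumerate}
\end{theorem}

\begin{remark}
We neither prove nor disprove the linear bound for modular forms. Theorem~\ref{T:global} misses it by the factor $3^{\log^*h}$. The module in Theorem~\ref{T:local}(2) is the quotient of Pa\v sk\=unas's projective envelope of a supersingular representation by one element of the local deformation ring. That element is built by successive approximation, and we have no reason to think that it is automorphic. The theorem does show that a proof of the linear bound must use a property of completed homology that such quotients lack.
\end{remark}

\subsection{Overview of the proofs}
Let $c_n$ be the coefficients of the characteristic series of $U_p$, and let $g_n$ be those of the ghost series. For local constancy it is enough to find, near each vertex of the ghost polygon, an index $n$ for which $c_n/g_n$ is not very small. The delicate vertices are the two ends of the range of newforms of a weight $k$. The ghost slopes jump there by a constant times $k$, so an index at distance $L$ gives a modulus of size $Lk$.

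\underline{Step I.} We bound each principal minor of $U_p$, divided by $g_n$, with an error independent of $n$. There are two inputs. One is the corank argument of \cite[\S3]{LTXZ}. The other is a version, for small discs, of the halo estimate of Liu, Wan and Xiao \cite{LWX}. The Atkin--Lehner involution then provides indices where $c_n/g_n$ is not small; this use of it also comes from \cite{LWX,LTXZ}. (In a fixed weight, a sharpness result for Hodge bounds was recently obtained by W.~Wang \cite{WW}.)

\underline{Step II.} These bounds fail when the middle of the range of newforms of another weight $k'$ is near our vertex and $k'$ is $p$-adically close to $k$. This is a near-Steinberg situation in the sense of \cite{LTXZ}. We show that the relevant part of the characteristic series is then a function on an explicit double cover of a bidisc, in which weight $k$ is a cubic curve. Counting zeros on the cubic shows that $L$ at most triples. (Compare the discs with holes that Rozensztajn \cite{Ro} found among crystalline deformation spaces.) The offending weights form an exponential tower, so there are at most $\log^*k+O(1)$ of them.

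\underline{Step III.} With the same cubic, we show that near $a_p=0$ the crystalline locus of a very large weight can approximate that of a smaller weight, up to a term with two simple poles. The residue of this term can be prescribed by choosing the large weight. We use it to raise, again and again, the order of contact between a crystalline locus and a hypersurface.

\subsection*{Roadmap of the paper}
Section~\ref{S:forms} recalls abstract forms and the ghost series. Section~\ref{S:minors} is Step I. Sections~\ref{S:cluster} and \ref{S:tower} carry out Step II and prove Theorems~\ref{T:global} and \ref{T:local}(1). Section~\ref{S:lower} is Step III and proves Theorem~\ref{T:local}(2).

\subsection{Notations}
The valuation $v$ satisfies $v(p)=1$. We write $(a)^+=\max\{a,0\}$. The valuation of a function on an affinoid is the infimum of the valuations of its values, and $F\equiv F'\bmod p^a$ means $v(F-F')\ge a$. A \emph{one-unit} is a function $F$ with $v(F-1)>0$. Once a centre $x_0\in\ZZ_p$ is fixed, $v_e$ is the Gauss valuation of the disc $v(x-x_0)\ge e$. We say that $t$ is \emph{generic of valuation $-s$} if it is the coordinate at the Gauss point of the circle $v(t)=-s$; then $v(\sum c_nt^n)=\min_n(v(c_n)-ns)$. Implied constants, and the meaning of ``large'', depend only on $p$ and the rank $m$ below.

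\section{Recollection of abstract forms and ghost series}\label{S:forms}

We follow \cite[\S2]{LTXZ}, but we work with $\mathrm{PGL}_2$ and with free modules, for which the dimension formulas are linear. Let $G=\mathrm{PGL}_2(\QQ_p)$ and $K=\mathrm{PGL}_2(\ZZ_p)$. Let $I\subset K$ be the upper Iwahori subgroup, put $\Pi=\left(\begin{smallmatrix}0&1\\p&0\end{smallmatrix}\right)$, and let $I^+=I\rtimes\langle\Pi\rangle$. Recall that $G=K*_II^+$.

\begin{definition}
An \emph{augmented module} is a finitely generated right $\ZZ_p[[K]]$-module $\rH$ with a continuous $G$-action extending that of $K$. It is \emph{projective} if it is projective over $\ZZ_p[[K]]$. It is \emph{free of rank $m$} if it is free of rank $m$ over $\ZZ_p[[K]]$ and free over $\ZZ_p[[I^+]]$. In that case we put $q=m(p+1)$.
\end{definition}

\begin{lemma}\label{L:cover}
Every augmented module is a quotient of a free one.
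\end{lemma}
\begin{proof}
For $m$ big enough, choose surjections onto $\rH$ from $\ZZ_p[[K]]^m$ and from $\ZZ_p[[I^+]]^{q/2}$. Both sources are free of rank $q$ over $\ZZ_p[[I]]$. By the uniqueness of projective covers and the Krull--Schmidt theorem, there is an $I$-isomorphism between them compatible with the maps to $\rH$. Use it to glue the two actions.
\end{proof}

\subsection{Spaces of abstract forms}
Let $\eps\in\ZZ/(p-1)$, let $x$ lie in the closed unit disc, and put $\psi=\omega^\eps\langle\cdot\rangle^{(x-1)/2}$, where $\omega$ is the Teichm\"uller character. An integral matrix $\gamma=\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)$ with $p\mid c$, $p\nmid d$ and $\det\gamma\neq0$ acts on the Tate algebra in $z$ by
\[
(F|\gamma)(z)=\psi\Big(\frac{(cz+d)^2}{p^{-v(\det\gamma)}\det\gamma}\Big)\,F\Big(\frac{az+b}{cz+d}\Big).
\]
The overconvergent forms for $\rH$ are the continuous $I$-equivariant maps from $\rH$ to this Tate algebra. They carry the operator $U_p$ of \cite[\S2.4]{LTXZ}. \emph{The classical weight $k$ corresponds to $x=k-1$.} For projective $\rH$ put
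\[
P^{(\eps)}(x,t)=\det(1+tU_p)=\sum_{n\ge0}c_n(x)t^n .
\]
The weights with trivial nebentypus form the set
\[
\cK=\{\kappa\in\ZZ_{\ge1}:\kappa\equiv2\eps+1\bmod(p-1)\}.
\]
Its elements are odd. We omit $\eps$ from the notation when it is fixed.

From now on $\rH$ is free of rank $m$. Choose a $\ZZ_p[[I]]$-basis $e_1,\dots,e_q$ with $e_a\Pi=e_{q+1-a}$. Give the form $e_a^*z^j$ the index $i=qj+a$ and the degree $\deg i=j$. Let $U$ be the matrix of $U_p$ in this basis.

\begin{proposition}\label{P:standard}
Specialize $x$ to an integer $j\ge1$, and put $\eps''=j-1-\eps$.
\begin{enumerate}
\item The $i$th row of $U$ is divisible by $p^{\deg i}$. The matrix is block upper triangular, with first block $U^\cl$ of size $qj$, and
\[
P^{(\eps)}(j,t)=\det(1+tU^\cl)\,P^{(\eps-j)}(-j,p^jt).
\]
\item The Atkin--Lehner map $W$ between the classical spaces for $\eps$ and $\eps''$ is antidiagonal, and $W^2=p^{j-1}$. If $j\notin\cK$, then $U''^{\cl}WU^\cl=\pm p^jW$.
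\item If $j\in\cK$, then $\eps''=\eps$, the matrix $U^\cl+W$ has rank at most $mj$, and
\[
\det(1+tU^\cl)=(1-p^{j-1}t^2)^{m(p-1)j/2}\det(1+tT_p+p^jt^2).
\]
Here $T_p$ acts on the $mj$-dimensional space of forms of level $K$.
\end{enumerate}
In all cases the slopes of $U^\cl$ lie in $[0,j]$.
\end{proposition}
\begin{proof}
See \cite[Propositions 2.12, 3.2 and 3.5]{LTXZ}; the proofs apply to any projective module. In (3) one has $U^\cl=W\iota\,\mathrm{pr}-W$, where $\iota$ and $\mathrm{pr}$ are the inclusion from and the trace to level $K$. The determinant formula follows from $\mathrm{pr}\,\iota=p+1$ and $\mathrm{pr}\,W\iota=T_p$.
\end{proof}

\begin{definition}
A weight $\kappa\in\cK$ has two \emph{ends}, $m\kappa$ and $mp\kappa$, and a \emph{centre} $b_\kappa=q\kappa/2$. Following \cite{BP}, put
\[
\mu_n(\kappa)=\big(\min\{n-m\kappa,\ mp\kappa-n\}\big)^+,\qquad
g_n(x)=\prod_{\kappa\in\cK}\big(p(x-\kappa)\big)^{\mu_n(\kappa)},\qquad f_n=c_n/g_n .
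\]
Thus $g_{n+1}g_{n-1}/g_n^2$ has a factor $p(x-\kappa)$ for each $\kappa$ with an end at $n$, and a factor $(p(x-\kappa))^{-2}$ if $n=b_\kappa$.
\end{definition}

Parts (2) and (3) of the next lemma are the counterparts of \cite[Proposition 2.17]{LTXZ} for free modules.

\begin{lemma}\label{L:ghost}
\begin{enumerate}
\item For any centre $x_0\in\ZZ_p$ and any integer $e\ge1$,
\[
v_e(g_n)=(1-p^{-e-1})\frac{n^2}{2q}+O(p^e),\qquad v_e(g_{n+1}/g_n)=(1-p^{-e-1})\frac nq+O(e).
\]
\item If $j\geq1$, $j\notin\cK$ and $n=qj$, then $v(g_n(j))+v(g''_n(j))=jn$ and $v(g_{n+1}(j)/g_n(j))=j$.
\item Let $\kappa\in\cK$, $b=b_\kappa$ and $\hat g_n=g_n/(x-\kappa)^{\mu_n(\kappa)}$. For $|\ell|\le\mu_b(\kappa)$, the number $v(\hat g_{b+\ell}(\kappa))-\ell(\kappa-1)/2$ is an even function of $\ell$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) The valuation $v_e(g_n)$ is the sum, over $0\le e'\le e$, of the sums of $\mu_n(\kappa)$ over a class modulo $(p-1)p^{e'}$. As a function of a real variable $\kappa$, $\mu_n$ is a tent with bounded slopes and area $(p-1)^2n^2/2pq$. So the $e'$th sum is $(p-1)p^{-e'-1}n^2/2q+O(p^{e'})$. Next, $\mu_{n+1}-\mu_n$ is $1$ for $2n/q<\kappa\le n/m$, is $-1$ for $n/mp<\kappa\le2n/q$, and vanishes otherwise. Its $e'$th sum is $(p-1)p^{-e'-1}n/q+O(1)$.

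(2) Let $u$ run over the positive integers with $j+u\in\cK$. We have
\[
\mu_n(j+u)/m=(pj-u)^+-(p+1)(j-u)^++(j-pu)^+ .
\]
Put $S_e(a)=\sum_{p^e\mid u}(a-u)^+$, so that $S_{e+1}(pa)=pS_e(a)$. Then
\[
v(g_n(j))/m=\sum_{e\ge0}\big(S_e(pj)-(p+1)S_e(j)+S_{e+1}(j)\big)=S_0(pj)-S_0(j)=\sum_{u<(p-1)j}(pj-u).
\]
The last sum has $j$ terms, and passing to $\eps''$ replaces $u$ by $(p-1)j-u$. This proves the first formula. The second valuation is $\sum_{j<u\le pj}(1+v(u))-\sum_{j/p<u\le j}v(pu)=j$.

(3) We have
\[
v\big((\hat g_{b+1}/\hat g_{b-1})(\kappa)\big)=2\sum_{0<i<\kappa/2}(1+v(i))-2\sum_{0<i<\kappa/2p}v(pi)=\kappa-1 .
\]
It remains to see that the second differences are symmetric about $b$. This is clear for the contributions of centres. For $\kappa'\in\cK$, the ends located at $m\kappa'$ contribute $1+v(\kappa-\kappa')+v(p\kappa-\kappa')$. This is invariant under $\kappa'\mapsto(p+1)\kappa-\kappa'$.
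\end{proof}

\section{Two estimates for principal minors}\label{S:minors}

\begin{notation}
For a set $J$ of $n$ positive integers, let $M_J(x)$ be the corresponding principal minor of $U$. Thus $c_n=\sum_JM_J$. Put
\[
E=E(J)=\sum_{i\in J}i-\frac{n(n+1)}2,\qquad \rho_b=\rho_b(J)=\#\{i\in J:i>b\}-(n-b)^+\quad(b\ge0).
\]
The $\rho_b$ are the lengths of the diagonals of a Young diagram with $E$ boxes. So they sum to $E$, increase up to $b=n$ and then decrease, and satisfy $\rho_b(\rho_b+|n-b|)\le E$. Therefore
\begin{equation}\label{E:diag}
\sum_{b\in S}\rho_b\le\frac ED+\max_{b\in S}\rho_b
\end{equation}
for every set $S$ whose gaps are at least $D$. For the same reason,
\begin{equation}\label{E:floor}
\sum_{i\in J}\Big\lfloor\frac{i-1}D\Big\rfloor-\sum_{i=1}^n\Big\lfloor\frac{i-1}D\Big\rfloor=\sum_{D\mid b}\rho_b=\frac ED+O(\sqrt E).
\end{equation}
\end{notation}

\begin{proposition}[Halo estimate on a small disc]\label{P:halo}
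For any centre $x_0\in\ZZ_p$ and $e\ge1$,
\[
v_e(M_J)\ge(1-p^{-e-1})\frac{n^2}{2q}+\frac Eq-O(p^{-e}E+p^e).
\]
\end{proposition}
\begin{proof}
Write $a=p^{e+1}Q+a_0$ with $0\le a_0<p^{e+1}$. Put
\[
\Theta=(z^p-z)^{p^e},\qquad\Theta_a=z^{a_0}\Theta^Q,\qquad w(a)=v(\lfloor a/p^e\rfloor!)=Q+v(Q!).
\]
Let $x=x_0+p^ex'$. Let $\mathcal T$ be the set of series $\sum_a\alpha_aZ^a/p^{w(a)}$ with $\alpha_a\in\mathcal O_{\mathbb C_p}\langle x'\rangle$. It is a ring, and it contains all divided powers of elements of the ideal $\mathfrak a=(p,Z^{p^e})$ of $\ZZ_p[[Z]]$.

First take $Z=pz$. The operator $U_p$ is a matrix of limits of integral combinations of operators $|\gamma$, where the first column of $\gamma$ is divisible by $p$. For such $\gamma$ we have $\Theta(\gamma z)\in\mathfrak a$ and $\langle cz+d\rangle^{p^e}\in1+\mathfrak a$. Hence $\Theta(\gamma z)^Q/Q!$ and $\langle cz+d\rangle^{x-1}$ lie in $\mathcal T$. So the coefficient of $z^a$ in $\Theta_{b'}|\gamma$ has valuation at least
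\[
a-w(a)+w(b')-\lfloor b'/p^{e+1}\rfloor .
\]

Next take $Z=\pi z$ with $v(\pi)=p^{1-e}$. The binomial theorem gives $\pi^{p^{e+1}}\Theta\equiv Z^{p^{e+1}}\bmod p^2$. So the divided powers of $\pi^{p^{e+1}}\Theta/p$ lie in $\mathcal T$, that is, $\pi^a\Theta_a/p^{w(a)}\in\mathcal T$. Inverting this unitriangular relation, we find that the coefficient of $\Theta_{b'}$ in $z^b$ has valuation at least $w(b)-w(b')-p^{1-e}(b-b')$.

Expand $M_J$ by the Cauchy--Binet formula through the basis $(\Theta_a)$. The terms involving $w$ cancel. We get
\[
v_e(M_J)\ge\min_{J'}\Big(\sum_{i\in J}\deg i-\sum_{i\in J'}\Big\lfloor\frac{\deg i}{p^{e+1}}\Big\rfloor-p^{1-e}\Big(\sum_{i\in J}\deg i-\sum_{i\in J'}\deg i\Big)\Big),
\]
where $J'$ is obtained from $J$ by lowering degrees, so that $E(J')\le E$. Now use \eqref{E:floor}, the inequality $\sqrt E\le p^{-e}E+p^e$, and $\sum_{i\le n}\lfloor(i-1)/D\rfloor=n^2/2D-n/2+O(D)$.
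\end{proof}

\begin{proposition}[Corank estimate]\label{P:corank}
Let $\kappa\in\cK$, $b=b_\kappa$ and $d=|n-b|$. There is an integer $\nu=\nu_\kappa(J)\ge0$, equal to $0$ if $\mu_n(\kappa)=0$, such that $M_J/g_n$ has a pole of order at most $\nu$ at $\kappa$, and
\[
\nu\le2\rho_b,\qquad E':=E-\nu(d+\nu/2)\ge0,\qquad\rho_n\le\nu+\sqrt{E'} .
\]
\end{proposition}
\begin{proof}
Assume $\mu_n(\kappa)>0$. Pair each index $i\le2b$ with $2b+1-i$. Let $J_1\subset J$ consist of the indices that exceed $2b$ or whose partner is in $J$. By Proposition~\ref{P:standard}, the submatrix of $U(\kappa)$ indexed by $J$ has rank at most $m\kappa+\#J_1$. So $M_J$ vanishes at $\kappa$ to order at least $n-m\kappa-\#J_1$.

If $n\le b$, take $\nu=\#J_1$ and $J''=J\setminus J_1$. The elements of $J_1$ have average at least $b+\frac12$. If $n>b$, let $J_2$ be the union of the pairs disjoint from $J$. Then $\#J_1-2d\le\#J_2$, and we take $\nu=\#J_2$ and $J''=J\cup J_2$. In both cases $\nu\le2\rho_b$, and comparing sums of indices gives $E\ge\nu(d+\nu/2)+E(J'')$. Finally $\rho_n\le\nu+\rho_n(J'')\le\nu+\sqrt{E(J'')}$.
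\end{proof}

\subsection{Combining the two estimates}
By a \emph{point} we now mean an element of $\ZZ_p$, or the Gauss point of a disc $v(x-x_0)\ge e$ with $x_0\in\ZZ_p$ and $e$ a large integer. Let $x$ be a point in the disc $v(x-x_0)\ge e$. Multiply $M_J/g_n$ by the factors $((x-\kappa)/p^e)^{\nu_\kappa}$ for $\kappa$ in this disc, and apply the maximum principle. By Lemma~\ref{L:ghost}(1) and the two propositions,
\begin{equation}\label{E:basic}
v\big((M_J/g_n)(x)\big)\ge\frac Eq-O(p^{-e}E+p^e)-\sum_{e'>e}\ \sum_{v(x-\kappa)\ge e'}\nu_\kappa(J).
\end{equation}
Say that $J$ is \emph{$r$-tame at $x$} if every $\kappa$ with $\nu_\kappa(J)>0$ and $v(x-\kappa)>r$ satisfies $|n-b_\kappa|\ge v(x-\kappa)^2$.

\begin{corollary}\label{C:tame}
If $r$ is large and $J$ is $r$-tame at $x$, then $v((M_J/g_n)(x))\ge E/2q-O(r^2)$. In particular this valuation exceeds $r^5$ when $E>r^6$.
\end{corollary}
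\begin{proof}
Take for $e$ a large constant in \eqref{E:basic}. By \eqref{E:diag}, the inner sum is at most $2Ep^{-e'}+2\sqrt E$ for $e'\le r$, and at most $2Ep^{-e'}+2E/e'^2$ for $e'>r$.
\end{proof}

\begin{definition}
Let $f_n^{[r]}$ be the sum of the $M_J/g_n$ with $\#J=n$ and $E(J)\le r^6$. We say that $n$ is \emph{$r$-good at $x_0\in\ZZ_p$} if $f_n^{[r]}$ is regular at $x_0$ and $v(f_n^{[r]}(x_0))\le r^5$.
\end{definition}

\begin{lemma}\label{L:good}
Let $r_0$ be a large integer, let $D=p^{r_0^3}$, and let $x_0\in\ZZ_p$.
\begin{enumerate}
\item Every interval of length $D$ in $[0,\infty)$ contains an $n$ that is $r_0$-good at $x_0$ and satisfies $|n-b_\kappa|\ge p^{r_0}$ whenever $v(x_0-\kappa)\ge r_0$.
\item There is $C_0=C_0(p,m,r_0)$ such that, for every $e\ge1$, every such interval of length $C_0e^3$ contains an $n$ as in (1) for which moreover $|n-b_\kappa|\ge\min\{v(x_0-\kappa),e\}^2$ whenever $v(x_0-\kappa)\ge r_0$.
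\end{enumerate}
\end{lemma}
\begin{proof}
(1) Let $u\equiv-x_0\bmod p^{r_0}$ with $|u|<p^{r_0}/2$. Since $p-1>3$, there is a class of $j$ modulo $p-1$ such that neither $j$ nor $2j+u$ is congruent to $2\eps+1$. Take any $j\ge1$ in this class with $v(j-x_0)\ge r_0^3-r_0$. If $v(x_0-\kappa)\ge r_0$, then $|\kappa-2j|>p^{r_0}/2$. So every $n$ with $|n-qj|\le q$ satisfies the distance condition. It suffices to show that one of them is good.

Work at $x=j$ and put $M=\det U^\cl$. For $J=([1,qj]\setminus S)\cup S'$ with $S'\subset(qj,\infty)$, Proposition~\ref{P:standard}(1),(2) and Jacobi's formula for the minors of an inverse give
\[
v(M_J)-j\#J\ge v(M)-qj^2+\sum_{i\in S}(j-1-\deg i)+\sum_{i\in S'}(\deg i-j).
\]
The classical slopes are $\le j$ and the others are $\ge j$. Hence $\min_n(v(c_n(j))-jn)=v(M)-qj^2$. Only sets $J$ between $[1,qj-q]$ and $[1,qj+q]$ can attain this value. So for some $n$ with $|n-qj|\le q$,
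\[
v\big(g_nf_n^{[r_0]}\big)(j)=v(M)+j(n-qj).
\]
By Corollary~\ref{C:tame} with $E=0$, we have $v(M)\ge v(g_{qj}(j))-O(1)$, and likewise for $\eps''$. Since $v(M)+v(M'')=qj^2$, Lemma~\ref{L:ghost}(2) gives $v(M)=v(g_{qj}(j))+O(1)$. The same lemma gives $v(g_n(j))\ge v(g_{qj}(j))+j(n-qj)-O(r_0)$, because the weights with centre near $qj$ have $v(j-\kappa)<r_0$. Thus $v(f_n^{[r_0]}(j))\le O(r_0)$.

Since $r_0^6<p^{r_0}$, the function $f_n^{[r_0]}$ has no pole on $v(x-x_0)\ge r_0$. Its valuation there is $\ge-O(r_0^2)$ by Corollary~\ref{C:tame}. So it has the same valuation at $x_0$ as at $j$.

(2) Only the conditions with $a=\min\{v(x_0-\kappa),e\}>p^{r_0/2}$ are new. In an interval of length $l$, they exclude at most $\sum_a(l/p^a+2)(2a^2+1)\le l/2D+O(e^3)$ integers. By (1) there are at least $l/D-1$ candidates, up to a harmless rounding.
\end{proof}

\section{Proof of the upper bound I: clusters}\label{S:cluster}

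\begin{notation}\label{N:cluster}
Let $\kappa\ne\kappa_c$ be in $\cK$, and let $n_0$ be an end of $\kappa$. Put
\[
b=b_{\kappa_c},\qquad n_0=b+\varsigma d\quad(\varsigma=\pm1,\ d\ge0),\qquad\delta=\kappa-\kappa_c,\qquad r=v(\delta).
\]
Let $R>d$ be an integer and put $e=\lceil\log_pR\rceil+3$. We call these data a \emph{cluster} if $2e\le r$. Then $b$ is much larger than $R$.

Put $\lambda=p$ if $n_0=m\kappa$, and $\lambda=1/p$ if $n_0=mp\kappa$. The weight $\bar\kappa=\kappa_c-\delta/\lambda\in\cK$ has an end at $b-\varsigma d$. Let $\DD$ be the disc $v(x-\kappa)\ge e-1$. Distinct weights in $\DD$ differ by more than $2R$. So $b$ and $b\pm d$ are the only ends or centres of such weights in $[b-R,b+R]$. For $|\ell|\le R$ we can therefore write
\[
g_{b+\varsigma\ell}=g_b\,\phi^\ell\gamma_\ell\,(x-\kappa_c)^{-|\ell|}(x-\kappa)^{(\ell-d)^+}(x-\bar\kappa)^{(-\ell-d)^+},
\]
where the $\gamma_\ell$ are units on $\DD$, $\gamma_1$ is constant, and $\phi$ is a rational function with $\phi(\kappa_c)=\pm p^{\varsigma(\kappa_c-1)/2}$. We fix either sign. These functions do not depend on $R$. Lemma~\ref{L:ghost}(3) gives the first formula below. Since $v(\gamma_1\gamma_{-1})=O(e)$, it implies $v(\gamma_1)=O(e)$, and then Lemma~\ref{L:ghost}(1) gives the second:
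\begin{equation}\label{E:gamma}
v(\gamma_{-\ell})=v(\gamma_\ell)+(\ell-d)^+v(\lambda)\quad(\ell\ge0),\qquad v(\gamma_{\ell+1}/\gamma_\ell)=\ell/q+O(e).
\end{equation}

We say that $J$ is \emph{in the window $R$} if $[1,b-R]\subset J\subset[1,b+R]$. Let
\[
P^R=\sum_{J\text{ in the window}}M_Jt^{\#J}=\sum_{|\ell|\le R}f^R_\ell\,g_{b+\varsigma\ell}\,t^{b+\varsigma\ell}.
\]
For such $J$, $\nu_{\kappa'}(J)>0$ forces $|b_{\kappa'}-b|<R$. So the only possible pole of $f_\ell^R$ on $\DD$ is $\kappa_c$. Put $X=x-\kappa$ and $y=t^\varsigma\phi(x)$, and define
\begin{equation}\label{E:Psi}
\Psi=\frac{P^R}{g_{n_0}t^{n_0}(1-y^{-2})^d}=\sum_{\ell}f_\ell^R\,\frac{\gamma_\ell}{\gamma_d}\,\frac{y^{\ell-d}}{(1-y^{-2})^d}\,(x-\kappa_c)^{d-|\ell|}X^{(\ell-d)^+}(x-\bar\kappa)^{(-\ell-d)^+}.
\end{equation}
Finally, introduce the coordinates
\[
\xi_1=\frac{x-\kappa_c}{y-y^{-1}},\qquad\xi_2=\frac{Xy+\lambda(x-\bar\kappa)y^{-1}}{x-\kappa_c},\qquad\zeta=\frac{\xi_1}y .
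\]
Since $X+\lambda(x-\bar\kappa)=(1+\lambda)(x-\kappa_c)$, they satisfy
\begin{equation}\label{E:surface}
X=\xi_1\xi_2-(1+\lambda)\zeta,\qquad\zeta(\xi_1\xi_2+\delta-\lambda\zeta)=\xi_1^2 .
\end{equation}
\end{notation}

\begin{lemma}\label{L:ring}
The function $\Psi$ lies in the ring $\mathcal O(\DD)[\xi_1,\xi_2]$.
\end{lemma}
\begin{proof}
By \eqref{E:surface} this ring contains $\zeta=\xi_1/y$. It then contains
\[
\xi_1y=\zeta+x-\kappa_c,\qquad Xy=\xi_1y\xi_2-(1+\lambda)\xi_1,\qquad\lambda(x-\bar\kappa)/y=(x-\kappa_c)\xi_2-Xy .
\]
The assertion is local on $\DD$. Note that $\Psi=\gamma_d^{-1}\xi_1^dP^R/(g_bt^b)$. Away from $\kappa_c$, each term of \eqref{E:Psi} is a regular function of $x$ times a product of $\xi_1$ and the elements just listed.

After localizing at $\kappa_c$, the ring contains $y^{\pm1}$ and $\xi_1^{-1}=(\xi_2-(1+\lambda)y^{-1})/X$. Now $P^R=\det(D_0+tU_0)$, where $U_0$ is the upper left block of $U$ of size $b+R$ and $D_0$ is the projector onto the last $2R$ indices. Let $W_0$ be the same block of $W$ at $x=\kappa_c$. It is supported on those $2R$ indices, and for $y=\pm1$ the matrix $D_0-tW_0$ has rank $R$. So $D_0+tU_0$ has corank at least $\mu:=b-m\kappa_c=\mu_b(\kappa_c)$ at both points. Hence $P^R\in(x-\kappa_c,\,y-y^{-1})^\mu$, and $P^R/g_b$ lies in the localized ring.
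\end{proof}

\subsection{The double cover}
Fix an integer $\ell_0$ with $d\le\ell_0<R$ and $T:=\lceil\ell_0/q\rceil\ge3$. Let $\BB$ be the bidisc $v(\xi_1)\ge e+T$, $v(\xi_2)\ge-T$. The second equation of \eqref{E:surface} defines a double cover of $\BB$, and the first maps this cover to $\DD$. So $\Psi=\Psi_0+\zeta\Psi_1$ with $\Psi_0,\Psi_1$ analytic on $\BB$.

The fibre $x=\kappa$ has two components. The first is the line $\xi_1=\zeta=0$, reached by letting $X\to0$ with $y=\delta\xi_2/X$. On it,
\begin{equation}\label{E:line}
\Psi=\Psi_0(0,\xi_2)=\sum_{\ell\ge d}(f^R_\ell\gamma_\ell/\gamma_d)(\kappa)\,\xi_2^{\ell-d}.
\end{equation}
The second is a cubic curve with parameter $u=1/y$. On it $\xi_1=\delta u/(1-u^2)$, $\xi_2=(1+\lambda)u$, and
\begin{equation}\label{E:cubic}
(1-u^2)^d\,\Psi=\sum_{\ell\le d}(f^R_\ell\gamma_\ell/\gamma_d)(\kappa)\,\delta^{d-|\ell|}(\kappa-\bar\kappa)^{(-\ell-d)^+}u^{d-\ell}.
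\end{equation}
Put
\[
w_\ell=v(\gamma_\ell/\gamma_d)-(\ell-d)T+e\,(d-|\ell|)^+,\qquad w=w_{\ell_0}.
\]
Then $w_d=0$, and by \eqref{E:gamma},
\begin{equation}\label{E:w}
w_\ell=w+(\ell-\ell_0)^2/2q+O(e|\ell-\ell_0|).
\end{equation}
Say that $\ell\ge0$ is \emph{visible with loss $\sigma$} if $f^R_\ell=F+F'$, where $F$ is analytic on $v(X)\ge e$ and $v(F(\kappa))\le\sigma<v_e(F')$.

\begin{lemma}\label{L:sheets}
Assume that $e$ is large.
\begin{enumerate}
\item Over the torus $v(\xi_1)=e+T$, $v(\xi_2)=-T$, the $\ell$th term of \eqref{E:Psi} has valuation at least $v(f^R_\ell)+w+(|\ell|-\ell_0)^2/3q-O(e^2)$. Consequently $\Psi_0$ and $\xi_1\xi_2\Psi_1$ have valuation $\ge w-O(e^2)$ on $\BB$.
\item There is a constant $C$ with the following property. Suppose that $\ell$ is visible with loss $\sigma$ and that $w_\ell-w+\sigma+Ce^2<\min\{T,r/2\}$. Then the term of $\Psi_0$ in $\xi_2^{\ell-d}$ (if $\ell\ge d$), or in $\xi_1^{d-\ell}$ (if $\ell\le d$), has valuation at most $w_\ell+\sigma$ on $\BB$.
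\end{enumerate}
\end{lemma}
\begin{proof}
Over the torus the cover splits into two sheets. Up to a relative error of valuation at least $\min\{T,r/2\}-2$, we have
\[
(\zeta,y,X)=(\xi_1/\xi_2,\ \xi_2,\ \xi_1\xi_2)\quad\text{on the first},\qquad
(\zeta,y,X)=(\xi_1\xi_2/\lambda,\ \lambda/\xi_2,\ -\xi_1\xi_2/\lambda)\quad\text{on the second}.
\]
To the same accuracy, $x-\kappa_c$ and $x-\bar\kappa$ agree with $X$.

(1) Leave aside the factors $f^R_\ell$. On the first sheet the term of index $\ell$ has valuation $w_\ell$. On the second, the term of index $-\ell$ has valuation
\[
v(\gamma_{-\ell}/\gamma_d)+(d-\ell)(T+v(\lambda))+(e-v(\lambda))(d-|\ell|)^+ .
\]
By \eqref{E:gamma} this equals $w_\ell$ for $\ell\ge0$, and $w_\ell+O(|\ell|)$ for $\ell<0$. The first claim follows from \eqref{E:w}. On both sheets $v(f^R_\ell)\ge-O(e^2)$ by Corollary~\ref{C:tame}, because every $J$ is $(e+1)$-tame at the relevant Gauss points. Solving for $\Psi_0$ and $\Psi_1$ from the values of $\Psi$ on the two sheets gives the second claim.

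(2) On the first sheet $v(\zeta)=v(\xi_1\xi_2)+2T$. Hence
\[
\Psi_0\equiv\sum_\ell(f^R_\ell\gamma_\ell/\gamma_d)(\kappa+\xi_1\xi_2)\;\xi_2^{\ell-d}(\xi_1\xi_2)^{(d-|\ell|)^+}\mod p^{\,w+\min\{T,r/2\}-O(e^2)}.
\]
On the right, the coefficient in question is the constant term of the Laurent expansion of $f^R_\ell\gamma_\ell/\gamma_d$ on $v(X)=e$. Its valuation is $v(F(\kappa))+v(\gamma_\ell/\gamma_d)$.
\end{proof}

The next proposition is the key to the upper bound.

\begin{proposition}\label{P:triple}
Let $L$ be large, and suppose that $r\ge L^{10}$ and $d<2r^2$. Let $d\le\ell_0\le d+L$ and $R=\ell_0^3$, and suppose that $\ell_0$ is visible with loss $e^5$. Assume one of the following:
\begin{itemize}
\item[(a)] $d\le L\le2\ell_0$;
\item[(b)] $d\ge L^{30}$, and some $\ell_1\in[d-L,d]$ is visible with loss $e^5$.
\end{itemize}
Then $b+\varsigma\ell_0$ is $r$-good at $\kappa$, and so is $n_0-\varsigma i$ for some $0\le i\le3L$.
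\end{proposition}
\begin{proof}
Note that $\ell_0\le3r^2$, $e=O(\log\ell_0)$ and $w=O(\ell_0^2)$.

\underline{Step 1: rescaling.} On the cubic, $\zeta=\xi_1\xi_2/(1+\lambda)$. Let $H$ be $\Psi_0+\xi_1\xi_2\Psi_1/(1+\lambda)$, divided by a constant of valuation $w-O(e^2)$ so as to be integral on $\BB$. By Lemma~\ref{L:sheets}(2), $H(0,\xi_2)$ has a term of degree $\le L$ and valuation less than $N_0$ on $\BB$. In case (b), so does $H(\xi_1,0)$. Here $N_0$ is an integer, with $N_0=O(e^5)$ in case (a) and $N_0=O(e^5+L^2)$ in case (b).

Regard $H$ as a series in $X_1=p^{-e-T-N_0}\xi_1$ and $X_2=p^{T-N_0}\xi_2$. On the closed unit disc, $H(0,X_2)$ has $a_2\le L$ zeros and valuation at most $(L+1)N_0$. In case (b) the same holds for $H(X_1,0)$, with $a_1\le L$ zeros. The cubic is
\[
X_1=\frac{\beta u}{1-u^2},\quad X_2=\alpha u,\qquad v(\alpha)=T-N_0+O(1),\quad v(\alpha\beta)=r-e-2N_0+O(1).
\]
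Our assumptions give $v(\alpha)>0$ and $v(\alpha\beta)>(L+1)N_0$. In case (b) they also give $v(\alpha)>(L+1)N_0$.

\underline{Step 2: counting zeros.} We claim that \eqref{E:cubic} has a coefficient of degree $\le3L$ and valuation $\le O(\ell_0^2)$. On the circle $|u|=|\alpha|^{-1}$ we have $|X_1|=|\alpha\beta|$. So there $H$ equals $H(0,\alpha u)$ up to a strictly smaller error. In case (a), the coefficient of $u^{a_2+2d}$ then proves the claim.

In case (b), multiplication by $(1-u^2)^d$ does not affect the claim, so we consider $H$ itself. If $|\beta|\ge1$, then $X_1$ is a coordinate on $|\beta u|<1$, and $H\equiv H(X_1,0)\bmod\alpha$ there. The claim follows. If $|\beta|<1$, consider the affinoid
\[
|u|\le|\alpha|^{-1},\qquad|u\mp1|\ge|\beta| .
\]
On its two inner boundary circles $|X_2|=|\alpha|$, so $H$ equals $H(X_1,0)$ up to a strictly smaller error. Therefore $H$ has $a_2+2a_1\le3L$ zeros $u_i$ on this affinoid, and it equals $H_0\prod_i(u-u_i)\cdot(1-u^2)^{-a_1}$ times a one-unit, with $H_0$ constant. The outer circle shows that $v(H_0)\le(L+1)N_0+Lv(\alpha)$. The coefficient of degree $\#\{i:|u_i|<1\}$ has valuation at most $v(H_0)$. This proves the claim.

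By Lemma~\ref{L:sheets}(2), the coefficient of $\xi_2^{\ell_0-d}$ in \eqref{E:line} also has valuation $\le O(\ell_0^2)$.

\underline{Step 3: enlarging the window.} Let $R\le R'<r^7$. Apply Lemma~\ref{L:sheets}(1), for the window $2R'$ and the same $\ell_0$, to the difference of the functions $\Psi$ for $2R'$ and $R'$. If $|\ell|\le R'/2$, the sets $J$ that occur have $E(J)\ge R'/2$, and Corollary~\ref{C:tame} applies. If $|\ell|>R'/2$, then $(|\ell|-\ell_0)^2/3q>R'$. So the difference has valuation at least $R'/5q$ on the double cover.

This cover contains the line over $v(\xi_2)\geq -T$ and the part $v(u)\ge T$ of the cubic. So the coefficients found in Step 2 change by amounts of valuation at least $R'/5q-3LT\ge\ell_0^3/6q$. We may thus double the window until $R'\in[r^7,2r^7)$ without changing their valuations.

For $|\ell-d|\le3L$, the factors multiplying $f_\ell^{R'}(\kappa)$ in \eqref{E:line} and \eqref{E:cubic} have valuation $\ge-O(\ell_0^2)$. Hence $v(f^{R'}_\ell(\kappa))\le O(r^4)$ for $\ell=\ell_0$ and for some $\ell\in[d-3L,d]$. The window $R'$ contains all $J$ of these sizes with $E(J)\le r^6$, and every $J$ in it is $r$-tame at $\kappa$. Corollary~\ref{C:tame} finishes the proof.
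\end{proof}

\section{Proof of the upper bound II: towers and local constancy}\label{S:tower}

We fix once and for all a large $r_0$ as in Lemma~\ref{L:good}.

\begin{proposition}\label{P:tower}
There is a constant $C$ with the following property. Let $n_0$ be an end of $\kappa\in\cK$. Then there is an $n\geq0$ with $\mu_n(\kappa)=0$ and $|n-n_0|\le C3^{\log^*\kappa}$ such that $v(f_n(x))\le C\log^5(2\kappa)$ whenever $v(x-\kappa)\ge C\log^5(2\kappa)$.
\end{proposition}
\begin{proof}
For $\kappa'\ne\kappa$ in $\cK$, put $r(\kappa')=v(\kappa-\kappa')$ and $d(\kappa')=|b_{\kappa'}-n_0|$. Two distinct such weights with $r'\le r''$ satisfy
\begin{equation}\label{E:spacing}
d'+d''\ge p^{r'} .
\end{equation}
So at most one weight has $r>p^{r_0/2}$ and $d\le D^{10^6}$. Choose $L_0\in\{D^2,D^{200},D^{20000}\}$ so that neither $r$ nor $d$ of that weight lies in $[L_0^{1/3},L_0^{30}]$. Call $\kappa'$ \emph{resonant} if $r\ge L_0^{10}$ and $d<2r^2$.

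List the resonant weights as $\kappa_1,\dots,\kappa_l$ with $r_1\le\dots\le r_l$. By \eqref{E:spacing}, $r_{i+1}\ge2^{r_i}$ and $d_{i+1}\ge p^{r_i}/2$ for $i\geq1$. Also $p^{r_l}\le|\kappa-\kappa_l|=O(\kappa+r_l^2)$. Hence
\[
r_l=O(\log2\kappa),\qquad l\le\log^*\kappa+O(1).
\]
Put $L_i=3^iL_0$. We prove by induction on $i$ that on each side of $n_0$ there is an $n$ such that:
\begin{itemize}
\item[(i)] $|n-n_0|\le L_i$, and $n$ is $r_i$-good at $\kappa$;
\item[(ii)] $|n-b_{\kappa'}|\ge r(\kappa')^2$ for every non-resonant $\kappa'\ne\kappa$ with $r(\kappa')>r_i$.
\end{itemize}
(If $n_0<L_0$, then $l=0$. We then ignore the left side, where $n=0$ satisfies the proposition.)

For $i=0$, take $n$ from Lemma~\ref{L:good}(1) with $L_0/2\le|n-n_0|\le L_0$. That lemma gives (ii) when $r\le p^{r_0/2}$. Let $\kappa'$ be non-resonant with $r>p^{r_0/2}$. If $d<L_0^{1/3}$, then $r<L_0^{1/3}$, and $|n-b_{\kappa'}|\ge L_0/3\ge r^2$. Otherwise $d>L_0^{30}$, hence $d\ge2r^2$, and $|n-b_{\kappa'}|\ge d/2\ge r^2$.

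Let $i\ge1$. Here (ii) follows from (i), since $d\ge2r^2\ge2L_i$. For (i), apply Proposition~\ref{P:triple} with $\kappa_c=\kappa_i$ and $L=L_{i-1}$. We are in case (a) if $i=1$ and $d_1<L_0^{1/3}$, and in case (b) otherwise. The indices from stage $i-1$ define $\ell_0$ and, in case (b), $\ell_1$. We check that they are visible, with $F=f_n^{[r_{i-1}]}$. We have $r_{i-1}\le e$ and $e^6<\ell_0/2\le|n-b|$. So the sets $J$ occurring in $F$ lie in the window, and $F$ has no pole on $\DD$. The weights $\kappa$ and $\kappa_{i+1},\dots,\kappa_l$ lie in $\DD$, so their centres are outside the window. By (ii), every $J$ of size $n$ in the window is therefore $r_{i-1}$-tame at the Gauss point of $v(X)\ge e$. Corollary~\ref{C:tame} gives $v_e(F')>r_{i-1}^5\geq v(F(\kappa))$. This is visibility with a loss at most $e^5$, which is all that the proof of Proposition~\ref{P:triple} uses. The induction is complete.

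At stage $l$, take the index $n$ with $\mu_n(\kappa)=0$. Every $J$ of size $n$ is $r_l$-tame at $\kappa$ and at the Gauss points of discs around $\kappa$. So $v(f_n(\kappa))\le r_l^5$. Moreover $f_n$ has no pole on a disc $v(x-\kappa)\ge O(\log2\kappa)$, and its valuation there is $\ge-O(r_l^2)$. The proposition follows.
\end{proof}

\begin{notation}\label{N:Q}
Let $h$ be large, $0\le s\le h$ and $x_0\in\ZZ_p$. Put $\Phi(x)=\min_n(v(c_n(x))-ns)$. Let $N_1=4qh$, and let $p^e$ be the least power of $p$ above $N_1$. Let $\kappa$ be an element of $\cK\cap[1,N_1]$ nearest to $x_0$. All the others satisfy $v(x_0-\kappa')<e$. Put $b=b_\kappa$, $r=(v(x_0-\kappa)-e)^+$ and $\bar r=\min\{r,N_1\}$. For real $n\ge0$, let
\[
Q(n)=n^2/2q-sn+\bar r\mu_n(\kappa).
\]
Suppose that $d=|n-b|$ and $0<\nu\le\mu_n(\kappa)$. Interpolating $Q$ linearly between $b-d-\nu$ and $b+d+\nu$ gives
\begin{equation}\label{E:convex}
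Q(n)+\nu(d+\nu/2)/q-\bar r\nu\ge\min Q .
\end{equation}
Let $n^*$ minimize $Q$, so $n^*\le N_1/2$. If $\mu_{n^*}(\kappa)>0$, then \eqref{E:convex} with $\nu\to0$ gives $|n^*-b|\ge q\bar r$. In that case $r=\bar r<N_1$.
\end{notation}

\begin{proposition}\label{P:Phi}
\begin{enumerate}
\item If $v(x-x_0)\ge e+N_1$, then $\Phi(x)\ge\min Q-O(h)$.
\item We have $\Phi(x_0)\le\min Q+O(h\,3^{\log^*h})$.
\end{enumerate}
\end{proposition}
\begin{proof}
(1) For $n>N_1$, Proposition~\ref{P:halo} on a disc of fixed radius gives $v(c_n(x))\ge ns$. For $n\le N_1$, put $\nu=\min\{\nu_\kappa(J),\mu_n(\kappa)\}$. Propositions~\ref{P:halo} and \ref{P:corank} give
\[
v(M_J(x))\ge n^2/2q+\big(1-O(1/h)\big)\nu(d+\nu/2)/q+\bar r(\mu_n(\kappa)-\nu)-O(h).
\]
Since $\nu(d+\nu/2)=O(h^2)$, we conclude by \eqref{E:convex}.

(2) By Lemma~\ref{L:ghost}(1), $v(g_n(x_0))-ns=Q(n)+O(h)$ for $n\le N_1$, provided that $\mu_n(\kappa)=0$ or $r=\bar r$. Put $\Delta=C_1\sqrt h$ with $C_1$ a large constant.

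Suppose first that $r>\sqrt h$ and that the end $n_0$ of $\kappa$ nearest to $n^*$ is within $3\Delta$ of it. Either $n^*=n_0$ or $Q'(n^*)=0$, so $Q(n_0)\le\min Q+O(h)$. The index $n$ of Proposition~\ref{P:tower} has $v(f_n(x_0))\le h$ and $Q(n)\le Q(n_0)+O(h\,3^{\log^*h})$. This proves (2) in this case.

In all other cases $Q\le\min Q+O(h)$ within $3\Delta$ of $n^*$. This range contains an interval of length $\Delta/2$ in which every $n$ satisfies
\[
\mu_n(\kappa)=0,\qquad\text{or}\qquad r=\bar r\ \text{ and }\ |n-b|\ge qr+\Delta/2 .
\]
Indeed, if $r\le\sqrt h$ we keep at distance $\Delta$ from $b$, and if $r>\sqrt h$ and $\mu_{n^*}(\kappa)>0$ we move from $n^*$ away from $b$. Choose $n$ in this interval by Lemma~\ref{L:good}(2). The sets $J$ with $\nu_\kappa(J)=0$ are $r_0$-tame at $x_0$.

If $\nu=\nu_\kappa(J)\ge1$, use \eqref{E:basic} on a disc of radius about $h^{-1/2}$. Bound the levels $e'\le e$ by \eqref{E:diag}, and note that only $\kappa$ occurs at higher levels. With Proposition~\ref{P:corank} and $d=O(h)$, this gives
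\begin{align*}
v\big((M_J/g_n)(x_0)\big)&\ge E/q-O(E/\sqrt h+\sqrt h)-2e\rho_n-\nu r\\
&\ge\nu\big(d/q-r-O(\sqrt h)\big)+E'/2q-2e\sqrt{E'}-O(\sqrt h)\ \ge\ \Delta/2q-O(\sqrt h).
\end{align*}
The implied constants here do not depend on $C_1$, so the result exceeds $r_0^5$. Hence $v(f_n(x_0))\le r_0^5$, and (2) follows.
\end{proof}

\subsection{Proof of Theorems~\ref{T:global} and \ref{T:local}(1)}
Let $t$ be generic of valuation $-s$, with $0\le s\le h$, so that $v(P(x,t))=\Phi(x)$. By Proposition~\ref{P:Phi}, $P(\cdot,t)$ has no zero on a disc $v(x-x_0)\ge O(h\,3^{\log^*h})$. The same then holds for every Fredholm series $P_1$ whose zero locus is contained in that of $P$. So $v(P_1(x,t))$ is constant on this disc, for each $s\le h$. Thus the slopes $<h$ of $P_1(x,\cdot)$ are constant there, with multiplicity.

The series of a projective augmented module divides that of a free module surjecting onto it. So Lemma~\ref{L:cover} gives Theorem~\ref{T:local}(1).

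For Theorem~\ref{T:global}, let $P_1$ be Coleman's characteristic series \cite{Co2} for overconvergent cusp forms of tame level $\Gamma_0(N)$, on the component containing the weights $k\equiv2\eps+2\bmod(p-1)$. Let $\widetilde H_1$ be the completed homology of the modular curves of this tame level. By Eichler--Shimura and \cite[\S4]{Em}, for $k>2$ every eigenvalue of $U_p$ on $S_k(\Gamma_0(Np))$ occurs on the Iwahori-equivariant maps $\widetilde H_1\to\mathrm{Sym}^{k-2}$. The module $\widetilde H_1$ is isomorphic to its twist by any character of the unit part of the determinant. Hence these eigenvalues occur at $x=k-1$ for the augmented module of central coinvariants of $\widetilde H_1$, and so for a free module surjecting onto it. Classical points are Zariski dense in the zero locus of $P_1$ \cite{Co1,CM}, so this locus is contained in that of $P$. Finally, slopes $<k-1$ are classical \cite{Co1}. \qed

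\section{Pa\v sk\=unas modules and the failure of the linear bound}\label{S:lower}

\subsection{The Pa\v sk\=unas module}\label{SS:Pask}
Let $\pi$ be the supersingular $\FF_p$-representation of $G$ with $K$-socle $1\oplus\mathrm{St}$ \cite{Br}. Let $\tP$ be the projective envelope of $\pi^\vee$ over $\ZZ_p$, and put $\cR=\mathrm{End}_G(\tP)$. We use the following facts; see \cite[\S6]{Pa1}, \cite[\S\S5--6]{Pa2} and \cite[\S4]{six}.
\begin{itemize}
\item $\cR\cong\ZZ_p[[X_1,X_2,X_3]]$ is the deformation ring, with fixed determinant, of the irreducible Galois representation $\bar r$ attached to $\pi$.
\item $\tP$ is projective over $\ZZ_p[[K]]$, and only $1$ and $\mathrm{St}$ occur in its $K$-cosocle. Each of the two multiplicity spaces is a quotient of $\cR$ isomorphic to $\FF_p[[T]]$, where $T$ is the Hecke operator.
\end{itemize}
Call an element $F$ of the maximal ideal of $\cR$ \emph{admissible} if it is nonzero in both quotients. Then $\tP$ is finite projective over $\ZZ_p[[F]][[K]]$, as in \cite[\S7]{LTXZ}. In particular $\tP/F\tP$ is a projective augmented module.

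The representations $\pi$ and $\bar r$ are isomorphic to their unramified quadratic twists. Twisting thus defines an involution of $\cR$, which acts by $T\mapsto-T$ on both quotients. We call elements \emph{odd} or \emph{even} accordingly. Since $\mathrm{ad}^0\bar r$ is the sum of a character and a two-dimensional representation, the tangent space is the sum of an even line and an odd plane. Choose odd $z_1,z_2\in\cR$ which give a basis of the odd cotangent space modulo $p$, and which are uniformizers in both quotients.

\begin{lemma}
For $i=1,2$ there is a projective augmented module $\rH_i$ such that the modules $\tP/(z_i-\tau)\oplus\rH_i$ form a family, over $\ZZ_p[[\tau]]$, of free augmented modules of rank $m=1$.
\end{lemma}
\begin{proof}
As a $K$-module, $\tP/z_i$ is the sum of the projective envelopes of $1$ and $\mathrm{St}$. So it is a summand of $\ZZ_p[[K]]$. As an $I^+$-module it is isomorphic to its twist by the sign of $I^+/I$. Hence the sum of two copies of it is induced from $I$, and by Krull--Schmidt it is a summand of $\ZZ_p[[I^+]]^{(p+1)/2}$. The two complements are isomorphic over $I$, and they glue to give $\rH_i$. Freeness lifts from $\tau=0$.
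\end{proof}

\subsection{Simple roots}\label{SS:roots}
From now on $m=1$ and $q=p+1$. Let $P_i(x,t,\tau)$ be the series of these two families. All our estimates hold for them uniformly in $\tau$. Call a function of $\tau$ and other variables \emph{$\sigma_0$-simple} if it differs from $\tau$ by a function of valuation $>\sigma_0$ on $v(\tau)\ge\sigma_0$. It then has a unique root $\tau$ in that disc. This root is simple and analytic in the other variables. Congruent $\sigma_0$-simple functions have congruent roots.

Along the graph of a simple root of $P_i$, the $U_p$-eigenspace is a line bundle. It comes from $\tP$, since $\rH_i$ does not depend on $\tau$. The action of $\cR$ on it defines an analytic map $V(x,t)$ to the deformation space, and the root is $z_i(V(x,t))$. If $F$ is admissible, the series of $\tP/F\tP$ vanishes wherever $F(V(x,t))=0$.

Suppose that $x=\kappa\in\cK$ and that the eigenform is classical and old. By \cite{BB,Cz}, $V(\kappa,t)$ is then a fixed twist of the crystalline representation of weight $\kappa+1$ with Frobenius eigenvalue $-1/t$. So it is the same for both families. By the uniqueness of simple roots and analytic continuation, on a connected region through such a point the two roots are $z_1(V)$ and $z_2(V)$ for a single map $V$. We write $\cZ(x,t)$ for this pair.

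\begin{definition}\label{D:regular}
For $\kappa\in\cK$ put
\[
d=\tfrac{p-1}2\kappa,\qquad\vartheta=d/q,\qquad y=p^{(\kappa-1)/2}t,\qquad\xi=y^{-1}+py,\qquad\sigma=\sigma_*+\log^2\kappa,
\]
where $\sigma_*$ is a large constant. We say that $(\eps,\kappa)$ is \emph{regular} if there are rational numbers $T_0>-\frac12$ and $\sigma_0\in(0,\sigma]$, with $|T_0-\vartheta|\le\sigma$, and constants $e_1,e_2$ with $|v(e_i)|\le\sigma$, such that
\begin{equation}\label{E:regular}
P_i(x,t,\tau)\big/\big(e_i\,g_\kappa(\kappa)\,t^\kappa(1-y^2)^d\big)
\end{equation}
is $\sigma_0$-simple on the region $v(x-\kappa)\ge\sigma$, $v(y)=T_0$, for $i=1,2$.

By Proposition~\ref{P:standard}, at $x=\kappa$ the function \eqref{E:regular} is a constant times $\det(p^{(\kappa-1)/2}\xi+T_p)$ times a one-unit. By the maximum principle, this multiple of the determinant is $\sigma_0$-simple on the whole disc $v(\xi)\ge-T_0$. So
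\[
\cZ(\kappa,t)=A(\xi),
\]
where $A=(A_1,A_2)$ is analytic on that disc, bounded by $1$, and odd. It parametrizes the crystalline locus near $a_p=0$. Let $B$ be the coefficient of $\xi^{-1}$ in the Laurent expansion of $\partial_x\cZ(\kappa,\cdot)$ on $v(\xi)=-T_0$. Both $A$ and $B$ are defined over $\QQ_p$, and $v(A'(0))\ge T_0$ and $v(B)\ge-T_0-\sigma$. We say that $(\eps,\kappa)$ is \emph{transversal} if moreover
\[
v(A_2'(0))\le\vartheta+\sigma\qquad\text{and}\qquad v\big(\det(A'(0),B)\big)\le\sigma .
\]
\end{definition}

\begin{lemma}\label{L:base}
The pair $(\eps,\kappa)=(0,1)$ is regular with $T_0=-\frac13$, and $A_1'(0),A_2'(0)$ are units. Let $y_\pm$ be the two square roots of $-1/p$. Then $\cZ$ is also defined near $(x,y)=(1,y_\pm)$, and $\det(A'(0),\partial_x\cZ(1,y_+))\ne0$.
\end{lemma}
\begin{proof}
We have $P_i(1,t,\tau)=t(1-t^2)^d(\xi+T_p)P_i^{(-1)}(-1,pt,\tau)$. By \S\ref{SS:Pask}, $T_p$ is a unit times $\tau$ in $\ZZ_p[[\tau]]$. This gives regularity with $\sigma_0=\frac14$, once $\sigma_*$ is large. It also gives the claim on $A'(0)$, and a simple root near $(1,y_\pm)$.

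Near these two points, $V(x,t)$ has a Zariski dense set of crystalline points. The representation $V(1,y_\pm)$ is irreducible with $a_p=0$. Its Frobenius eigenvalues have ratio $-1$, and both refinements are non-critical. So the two families are trianguline, with parameters determined by $(x,t)$ \cite[\S4.4]{BeCh}, \cite[\S6]{KPX}. Since the parameters recover $(x,t)$, their tangent planes are the two trianguline planes. By the theorem of the infinite fern \cite[Theorem 3.19]{Ch}, these span the three-dimensional tangent space, so they are distinct.

The involution exchanges the two planes, and both contain the crystalline line, which is odd. If the determinant vanished, one plane would also contain the even line. It would then be stable under the involution, a contradiction.
\end{proof}

In the rest of the paper, $\Lambda$ denotes any quantity bounded by a fixed power of $\log r$, where $r$ is as in the next proposition. Its value may change from line to line.

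\begin{proposition}\label{P:similar}
Let $(\eps,\kappa)$ be either $(0,1)$, or regular and transversal with $\kappa$ large. Let $a>0$ be a multiple of $p-1$ such that $r=v(a)$ is large and $a\le p^{2r}$. If $\kappa>1$, assume that $3\vartheta\le r\le\kappa^2$. Then
\[
(\eps^+,\kappa^+)=\big(\eps-\kappa,\ (p+1)a-\kappa\big)
\]
is regular and transversal. There are $\eta\in\QQ_p^\times$ and a vector $B'$ with $v(B')\ge-\vartheta-\Lambda$ such that
\begin{equation}\label{E:similar}
A^+(\eta u)\equiv A\big((p+1)u\big)+\frac{(p-1)a\,u}{1-u^2}\,B'\mod p^{r-\Lambda}\qquad(v(u)\ge1).
\end{equation}
If $\kappa>1$, then $B'\equiv-B\bmod p^{\vartheta-\Lambda}$.
\end{proposition}
\begin{proof}
On the component $\eps^+$, use Notation~\ref{N:cluster} for the weight $\kappa^+$, its end $n_0=\kappa^+$, the weight $\kappa_c=2a-\kappa$, and $R=r^3$. Then $\varsigma=1$, $\lambda=p$ and $\delta=(p-1)a$, and $d=(p-1)\kappa/2$ agrees with Definition~\ref{D:regular}. In this proof $y=t\phi(x)$ is the coordinate of the cluster. We write $y_0$ for the coordinate of Definition~\ref{D:regular} at $\kappa$, and regard $\cZ$ as a function of $(x,y_0)$. We compare the two weights along the fibre $x=j:=a-\kappa$.

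\underline{Step 1: the window.} Let $\Psi^\infty$ be defined like $\Psi$, with $P_i$ in place of $P^R$. Let $x_0\in\{j,\kappa^+\}$. We claim that
\begin{equation}\label{E:window}
\Psi^\infty\equiv\Psi\bmod p^{r^2}\qquad\text{if }v(x-x_0)\ge3r\text{ and }0<|v(y)|\le r .
\end{equation}
The functions $g_b$, $g_{n_0}$ and $\phi$ are units on this disc. By Lemma~\ref{L:ghost}(1), $v(\phi)=b/q+O(r)$. At the Gauss point of the disc every $J$ is $3r$-tame, so
\[
v\big(M_Jt^n/(g_bt^b)\big)\ge(n-b)^2/4q+E/2q-O(r^2).
\]
A set outside the window has $|n-b|+E\ge r^3$. Changing the normalization from $g_bt^b$ to that of $\Psi$ costs $O(r^2)$. This proves \eqref{E:window}.

By Lemma~\ref{L:good}(2) and Corollary~\ref{C:tame}, for $\tau=0$ there is an $\ell_0$, visible with loss $r_0^5$, with $q\sigma+e^3\le\ell_0-d\le\Lambda$. Then $T_0\le T\le T_0+\Lambda$ and $|w|\le\Lambda$. By Lemma~\ref{L:sheets}, $\Psi_0$ and $\Psi_1$ have valuation $\ge-\Lambda$ on $\BB$ for all $\tau$. Also, at $\tau=0$ the function $\Psi_0(0,\xi_2)$ has valuation $\le\Lambda$ on $v(\xi_2)=-T_0$.

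\underline{Step 2: the theta map.} On the fibre $x=j$ we have
\[
\xi_1=\frac{ay}{1-y^2},\qquad\xi_2=y^{-1}+py,\qquad\zeta=\frac a{1-y^2}.
\]
Proposition~\ref{P:standard}(1) reads
\begin{equation}\label{E:theta}
P_i^{(\eps^+)}(j,t,\tau)=\det(1+tU^\cl)\,P_i^{(\eps)}(\kappa-a,p^jt,\tau).
\end{equation}
In the last factor $y_0=p^{(\kappa_c-1)/2}t$. So $y=\chi y_0$ with $\chi=\pm\phi(j)/\phi(\kappa_c)$. Put $a'=a/(p-1)$. From the formula for $\mu_{b+1}-\mu_b$,
\[
\pm\chi=\prod_{0<i<\kappa_c/2}\frac{i+a'}i\prod_{0<i<\kappa_c/2p}\frac i{i-a'} .
\]
In the first product, the factors with $p\nmid i$ are $\equiv1\bmod p^r$. What remains is
\[
\prod_{0<i<\kappa_c/2p}\frac{i+a'/p}{i-a'}=\pm\prod_{0<i<\kappa/2p}\frac{a'/p+i}{a'-i}\equiv\pm1\mod p^{r-\Lambda},
\]
where the equality comes from $\kappa_c/2p=a'-a'/p-\kappa/2p$. Choose the sign of $\phi$ so that $\chi\equiv1\bmod p^{r-\Lambda}$.

On $v(y)=T_0$ we have $v(t)<-j$. So $\det(1+tU^\cl)$ is a constant times $t^{qj}$ times a one-unit. Since $qj+\kappa+2d=n_0$, regularity and \eqref{E:theta} show that $\Psi^\infty/e_i'$ is $\sigma_0$-simple on this circle, for some constant $e_i'$. On the same circle $\Psi^\infty\equiv\Psi_0(0,\xi_2)\bmod p^{r-\Lambda}$. By Step 1, $|v(e_i')|\le\Lambda$. By the maximum principle, $(\Psi_0+\zeta\Psi_1)/e_i'$ is then $\sigma_0$-simple on a polydisc
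\[
v(\xi_1)\ge\vartheta+\Lambda,\qquad v(\xi_2)\ge-T_0,\qquad v(\zeta)\ge\Lambda .
\]
Let $Z(\xi_1,\xi_2,\zeta)$ be the pair of roots for $i=1,2$, and put $B'=\partial_1Z(0)$. By \eqref{E:window} and \eqref{E:theta},
\begin{equation}\label{E:match}
Z\Big(\frac{ay}{1-y^2},\ y^{-1}+py,\ \frac a{1-y^2}\Big)\equiv\cZ(\kappa-a,\,y/\chi)\mod p^{r^2-\Lambda}
\end{equation}
for $v(y)=T_0$. In particular $Z(0,\xi,0)\equiv A(\xi)\bmod p^{r-\Lambda}$ on $v(\xi)\ge-T_0$.

\underline{Step 3: the vector $B'$.} Let $\kappa>1$. Expand \eqref{E:match} to first order in $a$ and $\chi-1$, and divide by $a$. On our circle $v(y^2)\ge2\vartheta-\Lambda$, and also $r\ge2\vartheta$. We obtain
\begin{equation}\label{E:polar}
\partial_x\cZ(\kappa,\cdot)\equiv-B'\xi^{-1}+(\text{a power series in }\xi)\mod p^{2\vartheta-\Lambda}\qquad(v(\xi)=-T_0).
\end{equation}
Hence $B'\equiv-B\bmod p^{\vartheta-\Lambda}$.

Let $\kappa=1$. Then \eqref{E:match} also holds at $y=y_\pm$, for the same reason. At these two points $\xi_2=0$, the values of $\zeta$ agree, and the values of $\xi_1$ are opposite. The right side is odd in $y$. Subtracting, we get
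\[
\frac{ay_+}{1-y_+^2}\,B'\equiv-a\,\partial_x\cZ(1,y_+)+(\text{a multiple of }A'(0))\mod p^{2r-\Lambda}.
\]
In both cases, by transversality or by Lemma~\ref{L:base}, we conclude that
\begin{equation}\label{E:jac}
v\big(\det(\partial_1Z(0),\partial_2Z(0))\big)\le\Lambda .
\end{equation}

\underline{Step 4: the new weight.} With $u=1/y$ and $X=x-\kappa^+$,
\[
\xi_1=\frac{(X+\delta)u}{1-u^2},\qquad\xi_2=\frac{X/u+(pX+(p+1)\delta)u}{X+\delta},\qquad\zeta=\xi_1u .
\]
These map the region $v(X)\ge3r$, $v(u)=1$ into the polydisc of Step 2. By \eqref{E:window}, $\Psi^\infty/e_i'$ is $\sigma_0$-simple there, and $\cZ^+\equiv Z\bmod p^{r^2-\Lambda}$. Put $\eta=p^{-(\kappa^+-1)/2}\phi(\kappa^+)$, so that $v(\eta)=-\vartheta^++O(r)$. At $X=0$, the coordinate $\xi^+$ equals $\eta u$ up to a factor $\equiv1\bmod p^{r^2}$. Since $\sigma^+\ge r^2$, this proves regularity, with $T_0^+=-v(\eta)-1$. Expanding $Z$ at $X=0$ gives \eqref{E:similar}.

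At $X=0$, the $x$-derivatives of $\xi_1$ and $\zeta$ are regular at $u=0$, while that of $\xi_2$ has polar part $1/(\delta u)$. So, modulo $p^{r^2/2}$,
\[
\eta A^{+\prime}(0)\equiv\delta\,\partial_1Z(0)+(p+1)\partial_2Z(0),\qquad B^+/\eta\equiv\partial_2Z(0)/\delta .
\]
The first formula gives $v(A_2^{+\prime}(0))=\vartheta^++O(r)$. The two together with \eqref{E:jac} give $v(\det(A^{+\prime}(0),B^+))\le\Lambda$.
\end{proof}

We now use the freedom in the choice of $a$.

\begin{proposition}\label{P:contact}
Let $(\eps,\kappa)$ be regular and transversal with $\kappa$ large. Let $L$ be odd, with $3\le L\le\log\kappa$. Let $F=z_1-\beta(z_2)$, where $\beta\in\ZZ_p[z]$ is odd, and suppose that $F(A(\xi))$ is divisible by $\xi^L$. Then one can choose $a$ in Proposition~\ref{P:similar}, with $p^\vartheta\le\kappa^+\le p^{(L+3)\kappa}$, and an odd polynomial $\sum_{j\le L}\beta_jz^j$ over $\ZZ_p$, such that
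\[
v(\beta_j)\ge\max\{L-j,1\}\,\vartheta-\Lambda
\]
and $F^+=F-\sum_j\beta_jz_2^j$ has $F^+(A^+(\xi))$ divisible by $\xi^{L+2}$.
\end{proposition}
\begin{proof}
Write $F(A(\xi))=\sum_{j\ge L}F_j\xi^j$, so that $v(F_j)\ge jT_0$. Since $A_1'(0)=\beta'(0)A_2'(0)$, the number
\[
\varrho=B_1-\beta'(0)B_2=-\det(A'(0),B)/A_2'(0)
\]
has valuation $-\vartheta+O(\sigma)$. Both $\varrho$ and $F_L$ lie in $\QQ_p$. Let $a$ be the least positive multiple of $p-1$ with
\[
(p-1)a\varrho\equiv(p+1)^LF_L\mod p^{(L+1)\vartheta}.
\]
Then $(L+1)\vartheta-O(L\sigma)\le r\le\log_pa\le(L+2)\vartheta+O(\sigma)$, so Proposition~\ref{P:similar} applies. By \eqref{E:similar},
\begin{align*}
F(A^+(\eta u))&\equiv(p+1)^LF_L\Big(u^L-\frac u{1-u^2}\Big)\mod p^{(L+1)\vartheta-\Lambda},\\
A_2^+(\eta u)&\equiv(p+1)A_2'(0)\,u\mod p^{2\vartheta-\Lambda}.
\end{align*}
In the first line the terms in $u^L$ cancel, and the lower terms have valuation $\ge L\vartheta-\Lambda$. In the second, $v(A_2'(0))=\vartheta+O(\sigma)$. Expand $F(A^+)$ as a series $\sum\beta_j(A_2^+)^j$. It is odd, and its coefficients with $j\le L$ satisfy the stated bounds.
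\end{proof}

\subsection{Proof of Theorem~\ref{T:local}(2)}
Apply Proposition~\ref{P:similar} to $(0,1)$ to get a large regular transversal weight $\kappa_1$. By \eqref{E:similar}, the ratio $A_1'(0)/A_2'(0)$ at $\kappa_1$ is a unit $\alpha\in\ZZ_p^\times$. Choose $\alpha'\in\{0,1,2\}$ so that $F_{(1)}=z_1-\alpha z_2-\alpha'z_2^3$ is admissible; each of the two quotients excludes at most one value.

Apply Proposition~\ref{P:contact} repeatedly, with $L_\nu=2\nu+1$ at the $\nu$th step. We obtain weights $\kappa_\nu$ and elements $F_{(\nu)}$. The latter converge to an element $F\equiv F_{(1)}\bmod p$, which is therefore admissible. Put
\[
\rH=\tP/F\tP ,
\]
and let $P_\rH$ be its series. Since $\kappa_{\nu+1}\le2^{\kappa_\nu^2}$, we have $L_\nu\ge\log^*\kappa_\nu$ for large $\nu$. Fix a large $\nu$ and drop the index from $\kappa_\nu$ and $L_\nu$. The bounds in Proposition~\ref{P:contact} give
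\begin{equation}\label{E:small}
v\big(F(A(\xi))\big)\ge L\vartheta/2-\Lambda\qquad\text{for }v(\xi)\ge-\vartheta/2 .
\end{equation}

We extend $\cZ$ to the region $\vartheta/2\le v(y)\le T_0$, $v(x-\kappa)\ge C\kappa$, for a constant $C$. At $x=\kappa$, the function \eqref{E:regular} is $\sigma_0$-simple on this annulus. Use Notation~\ref{N:Q} with $x_0=h=\kappa$ and $s=-v(t)\in[\kappa/q-\sigma-1,\kappa/2]$. Then $\mu_{n^*}(\kappa)=0$, and so $\min Q=Q(\kappa)-O(\sigma^2)$. By Proposition~\ref{P:Phi}(1), the function \eqref{E:regular} has valuation $\ge-O(\kappa)$ on a disc $v(x-\kappa)\ge O(\kappa)$. So it stays $\sigma_0$-simple for $v(x-\kappa)\ge C\kappa$, as required.

By \eqref{E:polar}, the coefficient of $\xi^{-1}$ in $\partial_x(F\circ\cZ)(\kappa,\cdot)$ has the same valuation as $\varrho$, namely $-\vartheta+O(\sigma)$. Let $t$ be generic with $v(y)=\vartheta/2$. Then $x\mapsto F(\cZ(x,t))$ has derivative of valuation $\le-\vartheta/2+O(\sigma)$ at $\kappa$, and its value there is bounded by \eqref{E:small}. Since $L\vartheta/2>C\kappa$, its Newton polygon shows that it has a zero with $v(x-\kappa)\ge L\vartheta/2$. By \S\ref{SS:roots}, this is a zero of $P_\rH(\cdot,t)$.

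It remains to detect this zero at an integer weight. We have $v(P_\rH(\kappa,t))\le0$. By Proposition~\ref{P:halo} for a free cover of $\rH$, the valuation of $P_\rH(\cdot,t)$ on a disc of fixed radius around $\kappa$ is $\ge-O_\rH(\kappa^2)$. So $P_\rH(\cdot,t)$ has $O_\rH(\kappa)$ zeros with $v(x-\kappa)\ge\kappa$. As $L$ is large, some integer $M\in[L\vartheta/4,L\vartheta/2)$ differs from $v(x-\kappa)$ for every zero $x$. Put $\kappa'=\kappa+(p-1)p^M$. Then
\[
v\big(P_\rH(\kappa',t)\big)<v\big(P_\rH(\kappa,t)\big).
\]
So the slopes $\le h:=\lceil(\kappa-1-\vartheta)/2\rceil$ differ in the weights $k=\kappa+1$ and $k'=\kappa'+1$. Both weights exceed $2h+2$, they are congruent modulo $(p-1)p^M$, and $M\ge c\,h\log^*h$ for a constant $c>0$. One component $\eps$ occurs for infinitely many $\nu$. \qed

\begin{thebibliography}{LTXZ}
\bibitem[BCh]{BeCh} J. Bella\"iche and G. Chenevier, \emph{Families of Galois representations and Selmer groups}, Ast\'erisque 324 (2009).
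\bibitem[BP]{BP} J. Bergdall and R. Pollack, \emph{Slopes of modular forms and the ghost conjecture}, Int. Math. Res. Not. (2019).
\bibitem[BB]{BB} L. Berger and C. Breuil, \emph{Sur quelques repr\'esentations potentiellement cristallines de $\mathrm{GL}_2(\QQ_p)$}, Ast\'erisque 330 (2010).
\bibitem[Br]{Br} C. Breuil, \emph{Sur quelques repr\'esentations modulaires et $p$-adiques de $\mathrm{GL}_2(\QQ_p)$. I}, Compositio Math. 138 (2003).
\bibitem[BC]{BC} K. Buzzard and F. Calegari, \emph{A counterexample to the Gouv\^ea--Mazur conjecture}, C. R. Math. Acad. Sci. Paris 338 (2004).
\bibitem[CE+]{six} A. Caraiani, M. Emerton, T. Gee, D. Geraghty, V. Pa\v sk\=unas and S. W. Shin, \emph{Patching and the $p$-adic Langlands program for $\mathrm{GL}_2(\QQ_p)$}, Compositio Math. 154 (2018).
\bibitem[Ch]{Ch} G. Chenevier, \emph{On the infinite fern of Galois representations of unitary type}, Ann. Sci. \'Ec. Norm. Sup\'er. 44 (2011).
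\bibitem[Co1]{Co1} R. Coleman, \emph{Classical and overconvergent modular forms}, Invent. Math. 124 (1996).
\bibitem[Co2]{Co2} R. Coleman, \emph{$p$-adic Banach spaces and families of modular forms}, Invent. Math. 127 (1997).
\bibitem[CM]{CM} R. Coleman and B. Mazur, \emph{The eigencurve}, London Math. Soc. Lecture Note Ser. 254 (1998).
\bibitem[Cz]{Cz} P. Colmez, \emph{Repr\'esentations de $\mathrm{GL}_2(\QQ_p)$ et $(\varphi,\Gamma)$-modules}, Ast\'erisque 330 (2010).
\bibitem[Em]{Em} M. Emerton, \emph{On the interpolation of systems of eigenvalues attached to automorphic Hecke eigenforms}, Invent. Math. 164 (2006).
\bibitem[GM]{GM} F. Gouv\^ea and B. Mazur, \emph{Families of modular eigenforms}, Math. Comp. 58 (1992).
\bibitem[KPX]{KPX} K. Kedlaya, J. Pottharst and L. Xiao, \emph{Cohomology of arithmetic families of $(\varphi,\Gamma)$-modules}, J. Amer. Math. Soc. 27 (2014).
\bibitem[LTXZ]{LTXZ} R. Liu, N. X. Truong, L. Xiao and B. Zhao, \emph{Slopes of modular forms and geometry of eigencurves}, arXiv:2302.07697.
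\bibitem[LWX]{LWX} R. Liu, D. Wan and L. Xiao, \emph{The eigencurve over the boundary of weight space}, Duke Math. J. 166 (2017).
\bibitem[Pa1]{Pa1} V. Pa\v sk\=unas, \emph{The image of Colmez's Montreal functor}, Publ. Math. IH\'ES 118 (2013).
\bibitem[Pa2]{Pa2} V. Pa\v sk\=unas, \emph{On the Breuil--M\'ezard conjecture}, Duke Math. J. 164 (2015).
\bibitem[Re]{Ren} R. Ren, \emph{Localized Gouv\^ea--Mazur conjecture}, arXiv:2206.11577.
\bibitem[Ro]{Ro} S. Rozensztajn, \emph{On the locus of $2$-dimensional crystalline representations with a given reduction modulo $p$}, arXiv:1705.01060.
\bibitem[Wan]{Wan} D. Wan, \emph{Dimension variation of classical and $p$-adic modular forms}, Invent. Math. 133 (1998).
\bibitem[WaL]{LW} L. Wang, \emph{The local and global ghost theorems in the non-generic case}, arXiv:2609.16714.
\bibitem[WaW]{WW} W. Wang, \emph{Divisibility of Fourier coefficients and the $U_p$-operator on weakly holomorphic modular forms}, arXiv:2612.46162.
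\end{thebibliography}
\end{document}
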